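\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\tn}[1]{\left|\!\left|\!\left|#1\right|\!\right|\!\right|}

\begin{document}

\title[Spin waves in rotor lattices]
{Propagating Spin Waves in Rotor Lattices with Conservative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the wave equation for the equilibrium fluctuations of a
lattice of plane rotors, in every dimension and at every temperature.
The Hamiltonian dynamics is perturbed by a possibly vanishing noise
that preserves energy and angular momentum. For the XY model the speed
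of the wave is at least the magnetization if $d\ge3$. If $d=2$ it is
positive exactly at and below the Berezinskii-Kosterlitz-Thouless
temperature.
\end{abstract}

\maketitle

\section{Introduction}

A system with a continuous symmetry is expected to carry, at low
temperature, a wave that does not exist at high temperature. Second
sound in superfluid helium and spin waves in planar magnets are the
classical examples. In the hydrodynamic theory of Halperin and
Hohenberg (\cite{hh}) the conserved charge and the phase of the order
parameter are conjugate variables, and on large scales they solve a
wave equation whose speed is fixed by a stiffness coefficient. The
prediction covers the entire ordered phase, far beyond the range of the
harmonic approximation. In dimension 2 it extends to the
Berezinskii-Kosterlitz-Thouless (BKT) phase (\cite{nf}), and the
stiffness should drop discontinuously to zero at the transition
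(\cite{nk}). These waves are seen in simulations (cf. \cite{el,lvr}),
but we know of no derivation from a nonlinear microscopic dynamics at a
fixed positive temperature.

Equations on the Euler scale have been obtained for Hamiltonian systems
with a weak conservative noise, starting with \cite{ovy}. For
anharmonic chains the Euler equations are derived in \cite{beo}. Their
linearization is shown to govern equilibrium fluctuations in \cite{ox},
which is the result closest to ours (see \cite{ho} for longer times at
weak anharmonicity). In these works every current is replaced by a
function of the conserved quantities. For plane rotors this replacement
gives zero, because the currents of energy and angular momentum have
vanishing equilibrium averages. That is the expected answer in
dimension 1 (\cite{sp}). In higher dimension it misses the wave, whose
second variable is the gradient of the phase. Vortices prevent this
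gradient from being conserved, and whether it is slow depends on the
long range correlations of the Gibbs measure.

More is known about static correlations. Gaussian limits are proven for
gradient fields with convex potentials (\cite{ns}, and \cite{gos} for
their reversible dynamics) and with some non-convex ones (\cite{bcs}).
Spin wave asymptotics hold for the Villain model in $d\ge3$ at low
temperature (\cite{dw}), and the preprint \cite{oai} treats the planar
XY spin field at low temperature. These results do not concern the
Hamiltonian evolution, and we do not use them.

Here we consider rotors on $\Z^d$ with random exchanges of neighboring
momenta. We prove that the fluctuations of angular momentum converge to
a Gaussian solution of the wave equation, with a stiffness given by a
variational formula that does not involve the noise. We need no
convexity, no rate of mixing and no restriction on the temperature. For
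the XY model we then show that the speed vanishes when correlations
decay exponentially, and is positive in the magnetized phase and in the
whole BKT phase.

The main step is to split the momentum current into a part that is
averaged out by the dynamics and a slow part, which plays the role of
the phase gradient. No local function is slow enough for this purpose.
We use a resolvent corrector, a device that goes back to \cite{kv} and
is applied to harmonic crystals with momentum noise in \cite{bo}. Ours
is built from an auxiliary Langevin dynamics of the angles, on the
diffusive time scale. Its time derivative along the rotor dynamics is
expressed by the operator of Helffer and Sj\"ostrand (\cite{hs}), which
we homogenize as in \cite{ns}. The coefficients of this operator change
sign, so ellipticity is lost. However the operator is nonnegative, and
we show that this is enough.

Some questions remain open. Without noise we prove only that the
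transport is ballistic. We do not compare our stiffness with the
helicity modulus defined by twisted boundary conditions, and we do not
obtain the exact size of the jump predicted in \cite{nk}. In $d\ge3$ we
do not decide whether the speed is positive at temperatures with
neither magnetization nor exponential decay.

\section{The dynamics}

Each site $x\in\Z^d$, $d\ge1$, carries an angle
$\theta_x\in\R/2\pi\Z$ and a momentum $p_x\in\R$. The formal
Hamiltonian is
\[
\frac12\sum_xp_x^2+U(\theta),\qquad
U(\theta)=\sum_x\sum_{j=1}^dV(\theta_{x+\be_j}-\theta_x),
\]
where $V$ is smooth, even and $2\pi$-periodic. The XY model is
$V=-\cos$. We write $\partial_x=\partial/\partial\theta_x$ and
$\nabla_jg(x)=g(x+\be_j)-g(x)$. The lattice Laplacian is
$\Delta=-\sum_j\nabla_j^*\nabla_j$, the shifts are
$\tau_xF(\theta)=F(\theta_{\cdot+x})$, and $\Lambda_n=\{-n,\dots,n\}^d$.

The generator is $L=A+\gamma S$, with
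\[
A=\sum_x\big(p_x\partial_x-\partial_xU\,\partial_{p_x}\big),\qquad
SF=\sum_{x,j}\big(F(\theta,p^{x,x+\be_j})-F(\theta,p)\big),
\]
where $p^{x,y}$ is obtained from $p$ by exchanging $p_x$ and $p_y$.
Both parts conserve the total momentum and the total energy. The energy
of site $x$ is
$e_x=\frac12p_x^2+\frac12\sum_{|y-x|=1}V(\theta_y-\theta_x)$.

Fix a temperature $T=\beta^{-1}>0$, and let $\nu$ be a Gibbs (DLR)
measure for $\beta U$ such that
\begin{equation}\label{H}
\begin{gathered}
\text{$\nu$ is invariant and ergodic under shifts,}\\
\text{and invariant under $\theta\mapsto-\theta$.}
\end{gathered}
\end{equation}
Let $\mu$ be the product of $\nu$ with independent centered Gaussian
momenta of variance $T$. The stationary process with law $\mu$ at each
time is constructed in Appendix A. Expectations are denoted by
$\langle\cdot\rangle$, and $m=\langle\cos\theta_0\rangle$ is the
magnetization.

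Let $\mc C$ be the space of real smooth local functions of $\theta$
that are invariant under a common rotation of all the angles. The
stiffness matrix $\Upsilon$ is defined by
\begin{equation}\label{stiff}
\begin{split}
\xi\cdot\Upsilon\xi&=\inf_{a\in\mc C}Q(\xi,a),\\
Q(\xi,a)&=\sum_j\big\langle V_j''\,(\xi_j+\tau_{\be_j}a-a)^2\big\rangle
+T\sum_x\big\langle(\partial_xa)^2\big\rangle,
\end{split}
\end{equation}
where $V_j''=V''(\theta_{\be_j}-\theta_0)$. For convex gradient fields
this is the formula of \cite{ns,gos}. Although $V''$ changes sign, we
will see in \eqref{Qlim} that $Q\ge0$. Hence the infimum is a
nonnegative quadratic form in $\xi\in\R^d$, and we can set
$\omega(\xi)=(\xi\cdot\Upsilon\xi)^{1/2}$.

For a real Schwartz function $f$ on $\R^d$ and $\ve>0$, put
$f^\ve(x)=\ve^{d/2}f(\ve x)$ and
\begin{gather*}
X^\ve(f)=\sum_xf^\ve(x)p_x,\qquad
E^\ve(f)=\sum_xf^\ve(x)\big(e_x-\langle e_0\rangle\big),\\
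\Psi^\ve(f)=\ve\sum_xf^\ve(x)\sin\theta_x .
\end{gather*}
A subscript $t\ge0$ on an observable means that it is evaluated at the
microscopic time $t/\ve$. We write
$\hat f(\xi)=\int e^{-i\xi\cdot y}f(y)\,dy$, and we include the factor
$(2\pi)^{-d}$ in $d\xi$.

\begin{theorem}\label{main}
Assume \eqref{H}, and let $\gamma=\gamma_\ve$ satisfy
$\gamma/\ve\to\infty$ and $\gamma\ve\to0$. Then
\begin{equation}\label{cov}
\lim_{\ve\to0}\big\langle X^\ve_t(f)X^\ve_s(g)\big\rangle
=T\int\hat f(\xi)\,\overline{\hat g(\xi)}\,
\cos\big((t-s)\omega(\xi)\big)\,d\xi,
\end{equation}
and the finite dimensional distributions of $X^\ve$ converge to those
of the centered Gaussian field with this covariance. Moreover, in
$L^2$,
\begin{equation}\label{joseph}
E^\ve_t(f)-E^\ve_0(f)\to0,\qquad
\Psi^\ve_t(f)-\Psi^\ve_0(f)-m\int_0^tX^\ve_s(f)\,ds\to0 .
\end{equation}
\end{theorem}

The limit field solves
$\partial_t^2X=\operatorname{div}(\Upsilon\operatorname{grad}X)$. The
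rate $\gamma$ may be constant, or vanish as long as the number of
exchanges per site diverges. The second limit in \eqref{joseph} is the
Josephson equation for the phase. It shows that the wave is visible in
the spins when $m\ne0$:
\[
\lim_{\ve\to0}\big\langle(\Psi^\ve_t(f)-\Psi^\ve_0(f))^2\big\rangle
=2m^2T\int|\hat f(\xi)|^2\,
\frac{1-\cos(t\omega(\xi))}{\omega(\xi)^2}\,d\xi .
\]

For the XY model let $\nu^+_\beta$ be the infinite volume limit of the
Gibbs measures with zero boundary angles. Let $\beta_c$ be the supremum
of the $\beta$ for which $\langle\cos(\theta_0-\theta_x)\rangle$ decays
exponentially under $\nu_\beta^+$. In $d=2$ this is the BKT point, and
$\beta_c<\infty$ by \cite{fs}. In $d\ge3$ we have $m>0$ for large
$\beta$ by \cite{fss}.

\begin{theorem}\label{speed}
Let $V=-\cos$. For every $\beta$ the measure $\nu_\beta^+$ satisfies
\eqref{H}, and $\omega(\xi)=c|\xi|$ for some $c=c(\beta)\ge0$.
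\begin{enumerate}
\item[(i)] If $\beta<\beta_c$, then $c=0$.
\item[(ii)] If $d\ge3$, then $c\ge m$.
\item[(iii)] If $d=2$ and $\beta\ge\beta_c$, then $c^2\ge c_0T$, where
$c_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

In particular the speed is discontinuous at the BKT point. The next
bound shows that, whenever $\Upsilon\ne0$, momentum moves on the Euler
scale also under the deterministic dynamics.

\begin{proposition}\label{det}
Assume \eqref{H} and let $\gamma=0$. Then
\[
\liminf_{t\to0}\ \liminf_{\ve\to0}\
\frac1{t^2}\big\langle(X^\ve_t(f)-X^\ve_0(f))^2\big\rangle
\ge T\int|\hat f(\xi)|^2\omega(\xi)^2\,d\xi .
\]
\end{proposition}

\section{Momentum currents}\label{sec:currents}

We call \emph{forms} the elements $w=(w_x)$ of
$\ell^2(\Z^d;L^2(\nu))$. The norms of this space and of the $L^2$
spaces of random variables are all denoted by $\|\cdot\|$, and their
scalar products by $(\cdot,\cdot)$. Put $p(w)=\sum_xp_xw_x$. Then
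$\|p(w)\|^2=T\|w\|^2$ and $Sp(w)=p(\Delta w)$, where $\Delta$ acts on
the index $x$. Let $\kappa=\gamma/\ve$ and $\mc D(F)=(F,-SF)$. By
Appendix A,
\begin{equation}\label{mart}
\Big\|F_t-F_0-\ve^{-1}\int_0^t(AF)_s\,ds\Big\|^2\le2t\kappa\,\mc D(F)
\end{equation}
for $F$ local, smooth in $\theta$ and polynomial in $p$. Statements of
this kind extend to sums of translates with summable coefficients, and
we use such extensions without comment.

Fix $t_0>0$ and an open ball $B\subset\R^d$ centered at the origin.
Constants $C$ may depend on $d,V,T,t_0,B$. Until further notice the test
functions are real with $\hat f\in C_c^\infty(B)$, and
$\ve B\subset(-\pi,\pi)^d$. We write $Df=(f_1,\dots,f_d)$ for the
gradient of $f$, and $\Omega$ for the Fourier multiplier $\omega$. For
random variables $R^\ve_t(f)$ we set
\[
\tn{R}=\limsup_{\ve\to0}\ \sup_{t\le t_0}\
\sup_{\|\hat f\|_\infty\le1}\|R^\ve_t(f)\| .
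\]

A \emph{symbol} is a bounded measurable map $b:B\to L^2(\nu)$. It
defines the form
\[
f^\ve[b]_x=\ve^{d/2}\int e^{i\ve\xi\cdot x}\hat f(\xi)\,
\tau_xb(\xi)\,d\xi .
\]
We have $f^\ve[1]=f^\ve$ and, by Parseval's identity,
\begin{equation}\label{pars}
\big(f^\ve[b],f^\ve[b']\big)
=\int|\hat f(\xi)|^2\,\big(b(\xi),b'(\xi)\big)\,d\xi .
\end{equation}
The noise is needed only for the following lemma, which is proven in
Section \ref{sec:BG}.

\begin{lemma}\label{BG}
Let $\kappa\to\infty$, and let $b_\ve$ be uniformly bounded symbols with
$b_\ve(\xi)\to b(\xi)$ in $L^2(\nu)$ for each $\xi\in B$. If
$\varphi(p)=p$ or $\varphi(p)=p^2-T$, then
\begin{equation}\label{BG1}
\tn{\int_0^t\Big(\sum_x\varphi(p_x)f^\ve[b_\ve]_x\Big)_sds}
\le C\sup_{\xi\in B}|\langle b(\xi)\rangle| .
\end{equation}
For each $z\in\Z^d\setminus\{0\}$,
\begin{equation}\label{BG2}
\tn{\int_0^t\Big(\sum_xp_xp_{x+z}f^\ve[b_\ve]_x\Big)_sds}=0 .
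\end{equation}
\end{lemma}

\subsection*{Local correctors}

Write $\partial F=(\partial_xF)_x$. For a finitely supported form with
smooth local components define
\[
\delta w=\sum_x\big(w_x\partial_xU-T\partial_xw_x\big).
\]
By the DLR equations, for every smooth local $F$,
\begin{equation}\label{ibp}
(F,\delta w)=T(\partial F,w).
\end{equation}
The Hamiltonian current appears in $\ve^{-1}AX^\ve(f)=-Z^\ve(f)$, where
\begin{equation}\label{Z}
Z^\ve(f)=\ve^{-1}\delta f^\ve
=\ve^{-1}\sum_{x,j}\nabla_jf^\ve(x)\,V'(\theta_{x+\be_j}-\theta_x).
\end{equation}
Let $a=(a_1,\dots,a_d)$, with $a_j\in\mc C$ even in $\theta$. We
correct the current by setting
\begin{equation}\label{w}
\begin{split}
w^\ve_x&=f^\ve[1+i\ve\,\xi\cdot a]_x
=f^\ve(x)+\ve\sum_jf_j^\ve(x)\,\tau_xa_j,\\
Y^\ve(f)&=\ve^{-1}\delta w^\ve
=Z^\ve(f)+\sum_{x,j}f_j^\ve(x)\,
\tau_x\big(a_j\partial_0U-T\partial_0a_j\big).
\end{split}
\end{equation}

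\begin{lemma}\label{first}
Under the assumptions of Theorem \ref{main}, for every such $a$,
\[
\tn{X^\ve_t(f)-X^\ve_0(f)+\int_0^tY^\ve_s(f)\,ds}=0 .
\]
\end{lemma}

\begin{proof}
Apply \eqref{mart} to $F=p(w^\ve)$. Uniformly for
$\|\hat f\|_\infty\le1$ we have $\|F-X^\ve(f)\|=O(\ve)$ and
$\mc D(F)=T\sum_j\|\nabla_jw^\ve\|^2=O(\ve^2)$. So the right side of
\eqref{mart} is $O(\gamma\ve)$. A direct computation gives
\[
\ve^{-1}AF=-Y^\ve(f)+\sum_z\sum_x
\big(p_xp_{x+z}-T\mathbf 1_{z=0}\big)\,f^\ve[i\xi\cdot\partial_za]_x,
\]
with finitely many $z$. Since $\partial_0a_j$ is odd in $\theta$, it
has mean zero. By Lemma \ref{BG} the time integral of each term of the
sum over $z$ vanishes in the limit.
\end{proof}

\subsection*{Resolvent correctors}

We need an equation for $Y^\ve$, but $\ve^{-1}AY^\ve$ is in general of
order $\ve^{-1}$. We will approximate $Y^\ve$ by a non-local function
whose time derivative is of order one.

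Let $\mc H$ be the closure of $\mc C+i\mc C$ in $L^2(\nu)$, and let
$\mc C^1$ be the space of finitely supported forms with components in
$\mc C+i\mc C$. Define
\[
\mc L=\delta\partial,\qquad
(\mc Ww)_x=\mc Lw_x+(U''w)_x,\qquad
(U''w)_x=\sum_y(\partial_x\partial_yU)\,w_y .
\]
By Appendix A, $\mc L$ is essentially self-adjoint in $\mc H$. Since
$U''$ is bounded and symmetric, $\mc W$ is essentially self-adjoint on
$\mc C^1$ in $\ell^2(\Z^d;\mc H)$. We keep the names $\mc L$, $\mc W$
and $\partial$ for the closures. Since
$(F,\mc LF)=T\|\partial F\|^2$, the domain of $\partial$ contains that
of $\mc L$.

On $\mc C^1$ we have $\partial_y\delta w=(U''w)_y+\delta(\partial_yw)$.
This gives $\partial\mc L=\mc W\partial$ on $\mc C$, hence by duality
$\mc L\delta=\delta\mc W$ on $\mc C^1$. Together with \eqref{ibp} it
also gives
\begin{equation}\label{boch}
(\delta w,\delta w')=T(w,U''w')
+T^2\sum_{x,y}(\partial_xw_y,\partial_yw'_x).
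\end{equation}
By the Schwarz inequality in the last sum,
\begin{equation}\label{pos}
\|\delta w\|^2\le T(w,U''w)+T^2\sum_{x,y}\|\partial_yw_x\|^2
=T(w,\mc Ww).
\end{equation}
Therefore $\mc W\ge0$. Moreover $\delta$ extends by continuity to the
domain of $\mc W$, and \eqref{ibp} remains valid there for $F$ in the
domain of $\partial$.

\begin{lemma}\label{comm}
Let $\alpha>0$ and $w=\alpha(\alpha+\mc W)^{-1}f^\ve$. Then
\[
\delta w=\alpha(\alpha+\mc L)^{-1}\delta f^\ve,\qquad
\partial\delta w=\mc Ww,\qquad
\|\delta w\|^2=T(w,\mc Ww).
\]
\end{lemma}

\begin{proof}
For $F\in\mc C$,
\[
((\alpha+\mc L)F,\delta w)=T((\alpha+\mc W)\partial F,w)
=\alpha T(\partial F,f^\ve)=\alpha(F,\delta f^\ve).
\]
Essential self-adjointness gives the first identity. Since $f^\ve$ does
not depend on $\theta$, \eqref{boch} shows that
$(\delta w',\delta f^\ve)=T(w',\mc Wf^\ve)$ for $w'\in\mc C^1$. Hence
\[
T((\alpha+\mc W)w',\partial\delta w)
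=((\alpha+\mc L)\delta w',\delta w)=\alpha T(w',\mc Wf^\ve).
\]
Thus $\partial\delta w=\alpha(\alpha+\mc W)^{-1}\mc Wf^\ve=\mc Ww$. The
last identity follows from \eqref{ibp}.
\end{proof}

Up to normalization the transform
$w\mapsto\sum_xe^{-ik\cdot x}\tau_{-x}w_x$ is unitary. It decomposes
$\mc W$ into the operators
\[
\mc W(k)=\mc L+\sum_j(e^{ik_j}\tau_{\be_j}-1)^*\,V_j''\,
(e^{ik_j}\tau_{\be_j}-1)
\]
on $\mc H$, so $\mc W$ acts on symbols as $\mc W(\ve\xi)$. The
difference $\mc W(k)-\mc L$ is bounded and smooth in $k$. Consequently
$\mc W(k)\ge0$ for almost every $k$, and then for every $k$. In
particular, for $a\in\mc C$,
\begin{equation}\label{Qlim}
Q(\xi,a)=\lim_{\ve\to0}\ve^{-2}
\big(1+i\ve a,\ \mc W(\ve\xi)(1+i\ve a)\big)\ge0 .
\end{equation}

The kernel $\mc N$ of $\mc W(0)$ contains the constants. We do not need
to know whether it contains anything else. The operator $K_\xi$ below
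is the analogue of the spectral germ of \cite{bs}, without a spectral
gap.

\begin{lemma}\label{hom}
For each $\xi$ there is an operator $0\le K_\xi\le C|\xi|^2$ on $\mc N$
such that $(1,K_\xi1)=\omega(\xi)^2$ and, for every $\lambda>0$,
\[
u_\ve:=\lambda\big(\lambda+\ve^{-2}\mc W(\ve\xi)\big)^{-1}1
\ \longrightarrow\ u:=\lambda(\lambda+K_\xi)^{-1}1
\]
strongly in $\mc H$ as $\ve\to0$.
\end{lemma}

\begin{proof}
Write $W_\ve=\mc W(\ve\xi)=W_0+\ve W'+\ve^2W''+O(\ve^3)$. Here $W'$ and
$W''$ are bounded and symmetric, $\|W''\|\le C|\xi|^2$, and the error
is in operator norm.

Let $v\in\mc N$. Since $W_\ve\ge0$ for both signs of $\ve$, we have
$(v,W'v)=0$. For $a$ in the domain of $W_0$, the limit of
$\ve^{-2}(v+\ve a,W_\ve(v+\ve a))$ is then
\[
q(v,a)=(v,W''v)+2\operatorname{Re}(a,W'v)+(a,W_0a)\ge0 .
\]
It follows that $|(a,W'v)|^2\le(v,W''v)\|W_0^{1/2}a\|^2$. By the Riesz
theorem there is a unique $Gv$ in the closure of the range of
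$W_0^{1/2}$ with
\[
(a,W'v)=(W_0^{1/2}a,Gv)\quad\text{for all }a,
\qquad\|Gv\|^2\le(v,W''v).
\]
Define $K_\xi$ by $(v',K_\xi v)=(v',W''v)-(Gv',Gv)$. Then
$0\le K_\xi\le C|\xi|^2$ and
\[
q(v,a)=(v,K_\xi v)+\|W_0^{1/2}a+Gv\|^2 .
\]
The last term can be made arbitrarily small with $a\in\mc C+i\mc C$.
For $a',a''\in\mc C$ we have $q(1,a'+ia'')=Q(0,a')+Q(\xi,a'')$. Taking
the infimum gives $(1,K_\xi1)=\omega(\xi)^2$.

We turn to the convergence. Positivity of $W_{2\ve}$ replaces
ellipticity, since
\[
W_0=2W_\ve-W_{2\ve}+O(\ve^2)\le2W_\ve+O(\ve^2).
\]
We have $\|u_\ve\|\le1$ and $(u_\ve,W_\ve u_\ve)\le\lambda\ve^2$, so
$\ve^{-1}\|W_0^{1/2}u_\ve\|$ is bounded. Thus every weak limit point
$u_*$ of $u_\ve$ lies in $\mc N$. Test the equation for $u_\ve$ against
$v+\ve a$:
\begin{align*}
\lambda(1,v)={}&(u_\ve,\lambda v+W'a+W''v)\\
&+\ve^{-1}\big(W_0^{1/2}u_\ve,\,W_0^{1/2}a+Gv\big)+O(\ve).
\end{align*}
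Let $\ve\to0$ along the subsequence, use
$(u_*,W'a)=(Gu_*,W_0^{1/2}a)$, and then let $W_0^{1/2}a\to-Gv$. We get
$\lambda(1,v)=(u_*,(\lambda+K_\xi)v)$ for all $v\in\mc N$. Hence
$u_\ve\to u$ weakly.

In particular the convex functions $\lambda\mapsto\lambda^{-1}(1,u_\ve)$
converge pointwise on $(0,\infty)$ to the smooth function
$\lambda^{-1}(1,u)$. Their derivatives $-\lambda^{-2}\|u_\ve\|^2$ then
converge to $-\lambda^{-2}\|u\|^2$, and the convergence of $u_\ve$ is
strong.
\end{proof}

With $u_\ve=u_\ve(\xi)$ as in the lemma, define the slow current and
the symbol
\[
\widetilde Y^\ve(f)=\ve^{-1}\delta f^\ve[u_\ve],\qquad
b_\ve=\ve^{-2}\mc W(\ve\xi)u_\ve=\lambda(1-u_\ve).
\]
Lemma \ref{comm} with $\alpha=\lambda\ve^2$ gives
\begin{equation}\label{slow}
\begin{gathered}
\partial\widetilde Y^\ve(f)=\ve f^\ve[b_\ve],\\
\|\widetilde Y^\ve(f)\|^2=T\int|\hat f|^2(u_\ve,b_\ve)\,d\xi
\le\|Z^\ve(f)\|^2\le C\|Df\|_2^2,
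\end{gathered}
\end{equation}
where the last bound comes from \eqref{pos}. We have
$\|b_\ve\|\le\lambda$, and $b_\ve\to b:=K_\xi u$ by Lemma \ref{hom}.
Since $\|1-u\|\le C/\lambda$, uniformly in $\xi\in B$,
\begin{equation}\label{b}
\|b\|\le C,\qquad
\langle b\rangle=\omega^2+O(\lambda^{-1}),\qquad
(u,b)=\omega^2+O(\lambda^{-1}).
\end{equation}
The noise does not move the angles, so
$F_t-F_0=\ve^{-1}\int_0^tp(\partial F)_s\,ds$ for $F\in\mc C$. This
identity extends by continuity to the domain of $\partial$. Thus
\begin{equation}\label{exact}
\widetilde Y^\ve_t(f)-\widetilde Y^\ve_0(f)
=\int_0^tp\big(f^\ve[b_\ve]\big)_s\,ds .
\end{equation}

We now choose the local corrector. Given $\eta\in(0,1)$, take
$a_j\in\mc C$ with $Q(\be_j,a_j)\le\omega(\be_j)^2+\eta^2/d$. By
convexity of $Q$ and the symmetry of $\nu$ we can take $a_j$ even. Since
$Q(\xi,a)-\omega(\xi)^2$ is a nonnegative quadratic form in $(\xi,a)$,
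the triangle inequality gives
\begin{equation}\label{eta}
Q(\xi,\xi\cdot a)\le\omega(\xi)^2+\eta^2|\xi|^2 .
\end{equation}
The constants $C$ below do not depend on $\eta$ or $a$.

\begin{lemma}\label{second}
For this choice of $a$,
\begin{equation}\label{var}
\limsup_{\ve\to0}\Big|\,\|Y^\ve(f)\|-\sqrt T\,\|\Omega f\|_2\Big|
\le C\eta\|\hat f\|_\infty .
\end{equation}
If $\kappa\to\infty$, then also
\[
\tn{Y^\ve_t(f)-Y^\ve_0(f)-\int_0^tX^\ve_s(\Omega^2f)\,ds}\le C\eta .
\]
\end{lemma}

\begin{proof}
Put $v_\ve=1+i\ve\,\xi\cdot a$. By \eqref{pos} and \eqref{pars},
$\|Y^\ve(f)-\widetilde Y^\ve(f)\|^2\le T\int|\hat f|^2r_\ve\,d\xi$,
where
\begin{align*}
r_\ve&=\ve^{-2}\big(v_\ve-u_\ve,\mc W(\ve\xi)(v_\ve-u_\ve)\big)\\
&=\ve^{-2}(v_\ve,\mc W(\ve\xi)v_\ve)
-2\operatorname{Re}(v_\ve,b_\ve)+(u_\ve,b_\ve).
\end{align*}
For fixed $a$ and $\lambda$ this is bounded on $B$, uniformly in $\ve$.
By \eqref{Qlim} and \eqref{b} it converges to
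$Q(\xi,\xi\cdot a)-\omega^2+O(\lambda^{-1})$. By \eqref{eta}, dominated
convergence and stationarity,
\[
\tn{Y^\ve_t(f)-\widetilde Y^\ve_t(f)}\le C(\eta+\lambda^{-1/2}).
\]
With \eqref{slow} and \eqref{b} this gives \eqref{var}, by letting
$\lambda\to\infty$.

Next, $X^\ve(\Omega^2f)=p(f^\ve[\omega^2])$. Apply \eqref{BG1} to the
symbols $b_\ve-\omega^2$, whose limit has mean $O(\lambda^{-1})$. By
\eqref{exact},
\[
\tn{\widetilde Y^\ve_t(f)-\widetilde Y^\ve_0(f)
-\int_0^tX^\ve_s(\Omega^2f)\,ds}\le C\lambda^{-1}.
\]
Replace $\widetilde Y^\ve$ by $Y^\ve$ and let $\lambda\to\infty$.
\end{proof}

\subsection*{The wave equation}

We first show that the corrected current is asymptotically Gaussian.
The argument is the usual Stein integration by parts, and it needs only
ergodicity.

\begin{lemma}\label{clt}
For fixed $a$ and $f$ the limit $\sigma=\lim_{\ve\to0}\|Y^\ve(f)\|$
exists, and $Y^\ve(f)$ converges in law to a centered Gaussian variable
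of variance $\sigma^2$.
\end{lemma}

\begin{proof}
Write $Y=Y^\ve(f)$ and $\Gamma=T\ve^{-1}\sum_yw^\ve_y\partial_yY$. By
\eqref{ibp},
\[
\langle Y^2\rangle=\langle\Gamma\rangle,\qquad
\frac d{dr}\langle e^{irY}\rangle=-r\langle\Gamma e^{irY}\rangle .
\]
So it is enough to show that $\Gamma$ converges in $L^2$ to a constant.
For $F\in\mc C$ we have $\sum_y\partial_yF=0$. We may therefore
subtract $f^\ve(x)$ from $w^\ve_y$ in the next sum, and Taylor's formula
gives
\[
\ve^{-1}\sum_yw^\ve_y\,\partial_y\tau_xF
=\sum_jf^\ve_j(x)\,\tau_x\sum_z(z_j+\tau_za_j)\,\partial_zF+R_x,
\]
with $|R_x|\le C_{f,a,F}\,\ve^{1+d/2}(1+\ve|x|)^{-d-1}$. Apply this to
each term of \eqref{Z} and \eqref{w}. We obtain
\[
\Gamma=\ve^d\sum_x\sum_{j,l}f_j(\ve x)f_l(\ve x)\,\tau_xF_{jl}+O(\ve)
\]
uniformly in $\theta$, with $F_{jl}\in\mc C$ independent of $\ve$. The
mean ergodic theorem concludes the proof.
\end{proof}

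\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{first} and \ref{second},
\[
X^\ve_t(f)=X^\ve_0(f)-tY^\ve_0(f)
-\int_0^t(t-s)X^\ve_s(\Omega^2f)\,ds+R^\ve_t(f),
\]
with $\tn R\le C\eta$. The same equation with $R=0$ is solved by
\[
\bar X^\ve_t(f)=X^\ve_0\big(\cos(t\Omega)f\big)
-Y^\ve_0\big(\Omega^{-1}\sin(t\Omega)f\big).
\]
Both multipliers are entire functions of $\omega^2$, so they preserve
our class of test functions, even if $\Upsilon$ is degenerate. Since
$\omega^2\le C$ on $B$, Gronwall's lemma applies to
$\sup_{\|\hat f\|_\infty\le1}\|X^\ve_t(f)-\bar X^\ve_t(f)\|$ and gives
$\tn{X^\ve_t(f)-\bar X^\ve_t(f)}\le C\eta$.

A finite sum $\sum_kX^\ve_{t_k}(f^{(k)})$ is therefore asymptotically
within $O(\eta)$ in $L^2$ of $X^\ve_0(g)-Y^\ve_0(h)$, where
\[
g=\sum_k\cos(t_k\Omega)f^{(k)},\qquad
h=\sum_k\Omega^{-1}\sin(t_k\Omega)f^{(k)} .
\]
The variable $X_0^\ve(g)$ is Gaussian and independent of $Y_0^\ve(h)$.
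By Lemma \ref{clt} and \eqref{var}, their difference converges in law,
together with its variance, to a centered Gaussian variable of variance
$T\|g\|_2^2+T\|\Omega h\|_2^2+O(\eta)$. Let $\eta\to0$. The addition
formula for the cosine gives \eqref{cov} and the Gaussian limit.

For the energy, $\mc D(E^\ve(f))=O(\ve^2)$ and
\[
\ve^{-1}AE^\ve(f)=p\Big(f^\ve\Big[\frac12\sum_{|z|=1}
\frac{1-e^{i\ve\xi\cdot z}}{\ve}\,V'(\theta_z-\theta_0)\Big]\Big).
\]
The symbol is odd in $\theta$, so it has mean zero. For the spins,
$\mc D(\Psi^\ve(f))=0$ and
\[
\ve^{-1}A\Psi^\ve(f)-mX^\ve(f)=p\big(f^\ve[\cos\theta_0-m]\big).
\]
Thus \eqref{joseph} follows from \eqref{mart} and \eqref{BG1}.

Finally let $f$ be any Schwartz function. By \eqref{mart}, the
$\limsup$ of the norms of $X_t^\ve(f)$ and of the two variables in
\eqref{joseph} is at most $C(\|f\|_2+\|Df\|_2)$, with $C$ independent
of $B$. Since $B$ and $t_0$ are arbitrary, the theorem follows by
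density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{det}]
For $\gamma=0$ we have $X_t^\ve(f)-X_s^\ve(f)=-\int_s^tZ_r^\ve(f)\,dr$,
whose norm is asymptotically at most $C|t-s|\,\|Df\|_2$. So we may
assume $\hat f\in C_c^\infty(B)$. We drop $\ve$ and $f$ from the
notation and put $P=p(f^\ve[b_\ve])$. Since
$\langle X\widetilde Y\rangle=0$, stationarity and \eqref{exact} give
\[
\langle(X_0-X_t)\widetilde Y_0\rangle
=\langle X_t(\widetilde Y_t-\widetilde Y_0)\rangle
=t\langle XP\rangle+\int_0^t\langle(X_t-X_s)P_s\rangle\,ds .
\]
Let $\ve\to0$ and then $\lambda\to\infty$. By \eqref{pars},
\eqref{slow} and \eqref{b}, both $\langle XP\rangle$ and
$\|\widetilde Y\|^2$ tend to $T\|\Omega f\|_2^2$, while $\|P\|$ stays
bounded. Hence
\[
\sqrt T\,\|\Omega f\|_2\,\liminf_{\ve\to0}\|X_t-X_0\|
\ge tT\|\Omega f\|_2^2-C_ft^2 . \qedhere
\]
\end{proof}

\section{Boltzmann-Gibbs principle}\label{sec:BG}

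We prove Lemma \ref{BG}. Consider the closed subspaces of $L^2(\mu)$
made of the functions
\[
\sum_x\varphi(p_x)\,q_x(\theta),\qquad
\sum_{\{x,y\},\,x\ne y}p_xp_y\,q_{\{x,y\}}(\theta).
\]
On each of them $S$ is a bounded self-adjoint operator. It acts on the
index of $q$ as the generator of one random walk, or of two walks with
exclusion. Let $F$ belong to one of these spaces and put
$G=(1-\kappa S)^{-1}F$. Then $F=G-\kappa SG$. The estimate \eqref{fb}
of Appendix A extends to $G$ by density, and gives
\begin{equation}\label{kv}
\begin{split}
\Big\|\int_0^tF_s\,ds\Big\|^2
&\le\Big(t\|G\|+\sqrt{2t\kappa\,\mc D(G)}\Big)^2\\
&\le(t^2+2t)\,\big(F,(1-\kappa S)^{-1}F\big).
\end{split}
\end{equation}

In the case \eqref{BG1}, $S$ acts as $\Delta$ on the form
$f^\ve[b_\ve]$. On symbols, $(1-\kappa\Delta)^{-1}$ becomes the
contraction
\[
J_\ve(\xi)=\Big(1+\kappa\sum_j
|e^{i\ve\xi_j}\tau_{\be_j}-1|^2\Big)^{-1}.
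\]
For $\|\hat f\|_\infty\le1$ the right side of \eqref{kv} is thus at
most $C\int_B(b_\ve,J_\ve b_\ve)\,d\xi$. In the limit we may replace
$b_\ve$ by $b$. Let $\varrho_\xi$ be the spectral measure of $b(\xi)$
for the shifts. It lives on $(\R/2\pi\Z)^d$, and
\[
(b,J_\ve b)=\int\frac{\varrho_\xi(dk)}
{1+\kappa\sum_j|e^{i(\ve\xi_j+k_j)}-1|^2}.
\]
The integrand is at most 1, and it tends to 0 for $k\ne0$. By
ergodicity $\varrho_\xi(\{0\})=|\langle b(\xi)\rangle|^2$. Dominated
convergence proves \eqref{BG1}.

For \eqref{BG2} put $q=f^\ve[b_\ve]$. Choose a unit lattice vector
$\be$ with $z\cdot\be>0$, and let
\[
F^{(n)}=\sum_xq_x\,p_xp_{x+z+n\be},\qquad n\ge0 .
\]
These functions are orthogonal, each of norm $T\|q\|$. The pairs
$\{x,x+z+n\be\}$ and $\{x,x+z+(n+1)\be\}$ differ by one exchange, and
different $x$ give different transitions. By the Schwarz inequality,
for $G$ in the second subspace,
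\[
|(F^{(n)}-F^{(n+1)},G)|\le T\|q\|\,\mc D(G)^{1/2}.
\]
Comparing $F=F^{(0)}$ with the average of $F^{(0)},\dots,F^{(\ell-1)}$,
we find
\[
|(F,G)|\le T\|q\|\big(\ell^{-1/2}\|G\|+\ell\,\mc D(G)^{1/2}\big).
\]
For $G=(1-\kappa S)^{-1}F$ we have $(F,G)=\|G\|^2+\kappa\mc D(G)$.
Hence
\[
(F,G)\le T^2\|q\|^2\big(\ell^{-1}+\ell^2\kappa^{-1}\big).
\]
We insert this in \eqref{kv}, and let $\ve\to0$ and then
$\ell\to\infty$. \qed

\section{The speed in the XY model}

We prove Theorem \ref{speed}. The known facts (F1)--(F5) that we use
are stated in Section \ref{sec:facts}. By (F1), $\nu=\nu_\beta^+$
satisfies \eqref{H} and has all the symmetries of the lattice. These
symmetries act on $\mc C$, and by \eqref{stiff} they commute with
$\Upsilon$. Hence $\Upsilon=c^2I$.

\subsection*{Exponential decay}

Let $\beta<\beta_c$. By (F1) the function
$\langle\cos(\theta_x-\theta_y)\rangle$ decays exponentially, and it
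dominates $\langle\sin\theta_x\sin\theta_y\rangle$. We claim that for
some $\rho>0$
\begin{equation}\label{odd}
|\langle FG\rangle|\le C\|F\|_\infty\|G\|_\infty\,
|\Lambda|\,|\Lambda'|\,e^{-\rho\operatorname{dist}(\Lambda,\Lambda')}
\end{equation}
whenever $F$ and $G$ are continuous functions of the angles in the
finite sets $\Lambda$ and $\Lambda'$, and $F$ is odd.

We use the Ising embedding of \cite{wo}, in a finite box with zero
boundary angles. Given all the $\cos\theta_x$, the signs $\sigma_x$ of
$\sin\theta_x$ form an Ising model in zero field, with couplings
$J_{xy}=\beta|\sin\theta_x\sin\theta_y|$. Suppose that no
Fortuin-Kasteleyn cluster joins $\Lambda$ to $\Lambda'$. Then flipping
the clusters that meet $\Lambda$ changes the sign of $FG$. So the
conditional mean of $FG$ is bounded in absolute value by
$\|F\|_\infty\|G\|_\infty\sum_{x\in\Lambda,y\in\Lambda'}
\langle\sigma_x\sigma_y\rangle_J$. For $|x-y|>1$, two applications of
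(F2) give
\[
\langle\sigma_x\sigma_y\rangle_J\le\beta^2
\sum_{|z-x|=1}\ \sum_{|z'-y|=1}
|\sin\theta_z\sin\theta_{z'}|\,\langle\sigma_z\sigma_{z'}\rangle_J .
\]
The mean of each term is $\langle\sin\theta_z\sin\theta_{z'}\rangle$.
Passing to infinite volume proves \eqref{odd}.

Let $I=\sin(\theta_{\be_j}-\theta_0)$, and let $G_n$ be its conditional
expectation given the angles outside $\Lambda_n$. Then $G_n\in\mc C$ is
odd, bounded by 1, and depends only on the angles in
$\Lambda_{n+1}\setminus\Lambda_n$. By \eqref{odd},
$\|G_n\|^2=\langle IG_n\rangle\le Cn^de^{-\rho n}$. Using this for
$|x|_\infty\le4n$ and \eqref{odd} otherwise, we get
\begin{equation}\label{Gn}
s_n^2:=\max_j\sum_x|\langle G_n\tau_xG_n\rangle|\longrightarrow0 .
\end{equation}
For fixed outer angles, the elliptic equation
\[
\sum_{x\in\Lambda_n}
\big(\partial_xU\,\partial_x\phi-T\partial_x^2\phi\big)=I-G_n
\]
has a unique solution of conditional mean zero. It is smooth in all the
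angles, and rotation invariant by uniqueness. Thus $I=G_n+\delta w^n$
with $w^n\in\mc C^1$.

Insert the translates of this identity in \eqref{Z}, for a fixed
$f\ne0$ as in Section \ref{sec:currents}. We obtain
$Z^\ve(f)=R+\delta w$, with $\|R\|\le C_fs_n$ by \eqref{Gn}, and
$\|w\|\le C_{f,n}$. By \eqref{ibp} and \eqref{slow},
\[
T\int|\hat f|^2\langle b_\ve\rangle\,d\xi
=(Z^\ve(f),\widetilde Y^\ve(f))\le C_fs_n+C_{f,n}\lambda\ve .
\]
Let $\ve\to0$, then $n\to\infty$ and $\lambda\to\infty$. By \eqref{b}
we find $c^2\|Df\|_2^2=0$, which proves (i).

\subsection*{The magnetized phase}

We combine the classical Bogoliubov inequality (\cite{me}), applied to
the corrected current, with the infrared bound. Let $f\ne0$ be as in
Section \ref{sec:currents}, let $a$ satisfy \eqref{eta}, and put
$F=-\ve^{-1}\sum_x\Delta f^\ve(x)\sin\theta_x$. By \eqref{ibp} and
\eqref{w},
\[
\langle F\,Y^\ve(f)\rangle
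=-T\ve^{-2}\sum_x\Delta f^\ve(x)\langle w^\ve_x\cos\theta_x\rangle
\longrightarrow Tm\|Df\|_2^2 .
\]
By (F3), $\limsup\|F\|\le\sqrt T\|Df\|_2$. By \eqref{var},
$\limsup\|Y^\ve(f)\|\le c\sqrt T\|Df\|_2+C_f\eta$. The Schwarz
inequality and $\eta\to0$ give $m\le c$, which is (ii).

\subsection*{The BKT phase}

Let $d=2$. We iterate a Mermin-Wagner argument over scales, with the
corrector included. Fix a smooth $f$ equal to 1 for $|y|\le2$ and to 0
for $|y|\ge3$, and set $c_0=(16\|Df\|_2)^{-2}$. Suppose that
$c^2<c_0T$. Choose $\eta$ with $c^2+\eta^2<c_0T$, and $a$ as in
\eqref{eta}. Define
\[
w^R_x=f(x/R)+R^{-1}\sum_jf_j(x/R)\,\tau_xa_j,\qquad H_R=\delta w^R .
\]
As in \eqref{w}, $H_R$ belongs to $\mc C$ and depends only on the angles
within a bounded distance of the annulus $2R\le|x|\le3R$.

Let $\langle\cdot\rangle_R$ be the conditional expectation given the
angles in $|x|>4R$. The proof of \eqref{pos} only integrates by parts
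on the support of the form, so it applies to $w^R$ and
$\langle\cdot\rangle_R$. Together with Taylor's formula it gives
\[
\langle H_R^2\rangle_R\le TR^{-2}\sum_x\sum_{j,l}
(f_jf_l)(x/R)\,\langle\tau_xq_{jl}\rangle_R+O(R^{-1}),
\]
where $q_{jl}\in\mc C$ and
$\sum_{j,l}\xi_j\xi_l\langle q_{jl}\rangle=Q(\xi,\xi\cdot a)$.

Let $h\ge0$ be continuous, supported in $|y|\le3$, with integral 1.
Whatever the boundary conditions, every limit point as $R\to\infty$ of
the measures $F\mapsto R^{-2}\sum_xh(x/R)\langle\tau_xF\rangle_R$ is a
shift invariant Gibbs measure. By (F4) it equals $\nu$. By linearity we
conclude that, uniformly in the boundary condition,
\[
\limsup_{R\to\infty}\langle H_R^2\rangle_R
\le T(c^2+\eta^2)\|Df\|_2^2<(T/16)^2 .
\]
Hence $\langle|H_R|\rangle_R\le T/16$ for $R\ge R_0$, if $R_0$ is
large.

Put $R_l=4^lR_0$ and $F=e^{i(\theta_0-\theta_x)}$, with $|x|\ge R_n$.
For $l<n$ the vector field $\sum_yw^{R_l}_y\partial_y$ maps $F$ to
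$iF$. It annihilates $H_{R_k}$ for $k\ne l$. Indeed $w^{R_l}$ is
constant on the sites on which $H_{R_k}$ depends, and $H_{R_k}$ is
rotation invariant. Applying \eqref{ibp} $n$ times,
\[
(iT)^n\langle F\rangle
=\langle F\,H_{R_0}H_{R_1}\cdots H_{R_{n-1}}\rangle .
\]
For $k>l$ the function $H_{R_k}$ depends only on angles in
$|y|>4R_l$. We take absolute values and condition successively,
starting from the smallest scale. This gives
$|\langle F\rangle|\le16^{-n}$, so that
$\langle\cos(\theta_0-\theta_x)\rangle\le C|x|^{-2}$. By (F5) the decay
is then exponential, and $\beta\le\beta_c$.

We have shown that $c^2\ge c_0T$ for $\beta>\beta_c$. By (F1),
$Q(\be_1,a)$ is right continuous in $\beta$ for each $a\in\mc C$. So
the bound $Q(\be_1,a)\ge c_0T$ persists at $\beta_c$, and (iii)
follows. \qed

\section{Appendix A}

\subsection*{The infinite dynamics}

We follow the method of \cite{lll}. Attach independent Poisson clocks
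of rate $\gamma$ to the edges. The $n$-th partial dynamics freezes the
sites outside $\Lambda_n$ and uses only the clocks inside $\Lambda_n$.
By the DLR equations it preserves $\mu$, and its time reversal is
obtained by changing the sign of the Hamiltonian part.

Fix $\gamma$ and a microscopic time $r$. By the Borel-Cantelli lemma,
almost surely for large $n$, every stirring trajectory on $[0,r]$ that
meets $\Lambda_n$ has diameter less than $\sqrt n$. Away from the
boundary, a momentum equals its initial value plus the integral of the
force along such a trajectory. The force is a Lipschitz function of the
neighboring angles. Let $D_k(s)\le\pi$ be the largest distance at time
$s$ between the angles of the dynamics $n$ and $n'>n$, over the sites
with $|x|_\infty\le n-2k\sqrt n$. Then
\[
D_{k+1}(s)\le C\int_0^s(s-s')D_k(s')\,ds',\qquad
D_k(s)\le\pi\frac{(Cr^2)^k}{(2k)!}.
\]
So all the coordinates converge almost surely as $n\to\infty$, and this
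defines the process. Since the law at each time is always $\mu$, the
value of any $F\in L^2(\mu)$ at a given time converges in $L^2$.

Let $F$ be local, smooth in $\theta$ and polynomial in $p$. For the
partial dynamics with $n$ large, consider
\begin{align*}
M&=F_t-F_0-\int_0^t\big((\ve^{-1}A+\kappa S)F\big)_s\,ds,\\
M^*&=F_0-F_t-\int_0^t\big((-\ve^{-1}A+\kappa S)F\big)_s\,ds .
\end{align*}
These are the final values of a forward and a backward martingale
(cf. \cite{klo}, Chapter 2), and each has variance $2t\kappa\mc D(F)$.
We let $n\to\infty$. Half the difference of $M$ and $M^*$ gives
\eqref{mart}, and half their sum gives
\begin{equation}\label{fb}
\Big\|\kappa\int_0^t(SF)_s\,ds\Big\|^2\le2t\kappa\,\mc D(F).
\end{equation}

\subsection*{Essential self-adjointness}

This is a standard fact (cf. \cite{akr}), which we check in the
rotation invariant setting. The operator $\mc L$ preserves $\mc C$, and
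it is symmetric and nonnegative. It suffices to approximate each
$F\in\mc C$ by elements of $(1+\mc L)\mc C$. Let
\[
\mc L_n=\sum_{x\in\Lambda_n}\partial_xU\,\partial_x
-T\sum_{x\in\Z^d}\partial_x^2,\qquad F^{n,s}=e^{-s\mc L_n}F .
\]
The corresponding diffusion has additive noise and commutes with
rotations, so $F^{n,s}\in\mc C$ and
$\|F^{n,s}\|_\infty\le\|F\|_\infty$. Its Jacobian solves a linear
equation with bounded nearest neighbor coefficients. By Gronwall's
lemma, $\sum_xe^{|x|}|\partial_xF^{n,s}|\le C_Fe^{Cs}$ uniformly in $n$
and $\theta$. Hence $\|(\mc L-\mc L_n)F^{n,s}\|_\infty\le C_Fe^{Cs-n}$.
For $G=\int_0^re^{-s}F^{n,s}ds\in\mc C$ we get
\[
\|(1+\mc L)G-F\|_\infty\le e^{-r}\|F\|_\infty+C_Fe^{Cr-n}.
\]
We let $n\to\infty$ and then $r\to\infty$.

\section{Equilibrium facts}\label{sec:facts}

Here $V=-\cos$, and $\nu^+_{\beta,h}$ is the state with zero boundary
angles and the additional energy $-h\sum_x\cos\theta_x$, $h\ge0$.

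\smallskip
(F1) For finitely supported $k,l:\Z^d\to\Z$, Ginibre's inequalities
(\cite{gi}) state that, in finite volume,
\[
\langle\cos(k\cdot\theta)\cos(l\cdot\theta)\rangle
\ge\langle\cos(k\cdot\theta)\rangle\langle\cos(l\cdot\theta)\rangle\ge0
\]
for all nonnegative couplings and fields. So, with zero boundary
angles, $\langle\cos(k\cdot\theta)\rangle$ increases with $\beta$ and
$h$ and decreases with the volume. Therefore $\nu^+_{\beta,h}$ exists,
is even, is invariant under shifts and lattice symmetries, and is right
continuous in $\beta$ and $h$.

It is also mixing. Setting the angles to zero outside
$\Lambda_n\cup(x+\Lambda_n)$ and letting $|x|\to\infty$, then
$n\to\infty$, shows that
\[
\limsup_{|x|\to\infty}
\langle\cos(k\cdot\theta\pm l\cdot\theta_{\cdot+x})\rangle
\le\langle\cos(k\cdot\theta)\rangle\langle\cos(l\cdot\theta)\rangle .
\]
By Ginibre's inequality the average over the two signs is at least the
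right side. So both terms converge to it.

\smallskip
(F2) In a ferromagnetic Ising model in zero field,
$\langle\sigma_x\sigma_y\rangle_J\le
\sum_zJ_{xz}\langle\sigma_z\sigma_y\rangle_J$ for $x\ne y$
(\cite{gr}).

\smallskip
(F3) For finitely supported $g$, hence for summable $g$, the measure
$\nu_\beta^+$ satisfies
\[
\Big\langle\Big(\sum_x\Delta g(x)\sin\theta_x\Big)^2\Big\rangle
\le T\sum_{x,j}\big(\nabla_jg(x)\big)^2 .
\]
This is proven in \cite{fss} for periodic boundary conditions and any
$h$. By \cite{mmp}, the shift invariant Gibbs measure is unique at each
$h>0$ where the free energy is differentiable in $h$. For these $h$ the
periodic states converge to $\nu^+_{\beta,h}$. By convexity there are
such $h$ arbitrarily close to 0, and we conclude by (F1).

\smallskip
(F4) For $d=2$ and $h=0$ there is a unique shift invariant Gibbs
measure at every temperature (\cite{bfl}).

\smallskip
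(F5) With free boundary conditions, the function
$G(x)=\langle\cos(\theta_0-\theta_x)\rangle$ satisfies
\[
G(x)\le\sum_{|y|_\infty=n}G(y)G(x-y),\qquad|x|_\infty>n
\]
(\cite{li,ri}). Hence $G$ decays exponentially as soon as
$\sum_{|y|_\infty=n}G(y)<1$ for some $n$. In $d=2$ the free state
equals $\nu_\beta^+$ by (F4).

\begin{thebibliography}{99}

\bibitem{akr} S. Albeverio, Yu. G. Kondratiev, M. R\"ockner,
\emph{Uniqueness of the stochastic dynamics for continuous spin systems
on a lattice}, J. Funct. Anal. 133 (1995).

\bibitem{bo} G. Basile, S. Olla, \emph{Energy diffusion in harmonic
system with conservative noise}, J. Stat. Phys. 155 (2014).

\bibitem{bs} M. Sh. Birman, T. A. Suslina, \emph{Second order periodic
differential operators. Threshold properties and homogenization},
St. Petersburg Math. J. 15 (2004).

\bibitem{beo} N. Braxmeier-Even, S. Olla, \emph{Hydrodynamic limit for
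a Hamiltonian system with boundary conditions and conservative noise},
Arch. Ration. Mech. Anal. 213 (2014).

\bibitem{bfl} J. Bricmont, J. R. Fontaine, L. J. Landau, \emph{On the
uniqueness of the equilibrium state for plane rotators}, Comm. Math.
Phys. 56 (1977).

\bibitem{bcs} S. Buchholz, C. Cotar, F. Schweiger, \emph{Gradient Gibbs
measures with non-convex potentials and the universality class of the
Gaussian Free Field}, arXiv:2608.14526.

\bibitem{dw} P. Dario, W. Wu, \emph{Massless phases for the Villain
model in $d\ge3$}, arXiv:2002.02946.

\bibitem{el} H. G. Evertz, D. P. Landau, \emph{Critical dynamics in the
two-dimensional classical XY model: a spin-dynamics study}, Phys. Rev.
B 54 (1996).

\bibitem{fss} J. Fr\"ohlich, B. Simon, T. Spencer, \emph{Infrared
bounds, phase transitions and continuous symmetry breaking}, Comm.
Math. Phys. 50 (1976).

\bibitem{fs} J. Fr\"ohlich, T. Spencer, \emph{The Kosterlitz-Thouless
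transition in two-dimensional abelian spin systems and the Coulomb
gas}, Comm. Math. Phys. 81 (1981).

\bibitem{gos} G. Giacomin, S. Olla, H. Spohn, \emph{Equilibrium
fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. 29
(2001).

\bibitem{gi} J. Ginibre, \emph{General formulation of Griffiths'
inequalities}, Comm. Math. Phys. 16 (1970).

\bibitem{gr} R. B. Griffiths, \emph{Correlations in Ising ferromagnets
III}, Comm. Math. Phys. 6 (1967).

\bibitem{hh} B. I. Halperin, P. C. Hohenberg, \emph{Hydrodynamic theory
of spin waves}, Phys. Rev. 188 (1969).

\bibitem{ho} K. Hayashi, S. Olla, \emph{Nonlinear fluctuations for a
chain of weakly anharmonic oscillators with stochastic perturbation},
arXiv:2510.12922.

\bibitem{hs} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for
Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).

\bibitem{kv} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem
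for additive functionals of reversible Markov processes and
applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

\bibitem{klo} T. Komorowski, C. Landim, S. Olla, \emph{Fluctuations in
Markov Processes}, Springer, 2012.

\bibitem{lll} O. E. Lanford, J. L. Lebowitz, E. H. Lieb, \emph{Time
evolution of infinite anharmonic systems}, J. Stat. Phys. 16 (1977).

\bibitem{lvr} X. Leoncini, A. D. Verga, S. Ruffo, \emph{Hamiltonian
dynamics and the phase transition of the XY model}, Phys. Rev. E 57
(1998).

\bibitem{li} E. H. Lieb, \emph{A refinement of Simon's correlation
inequality}, Comm. Math. Phys. 77 (1980).

\bibitem{me} N. D. Mermin, \emph{Absence of ordering in certain
classical systems}, J. Math. Phys. 8 (1967).

\bibitem{mmp} A. Messager, S. Miracle-Sol\'e, C.-E. Pfister,
\emph{Correlation inequalities and uniqueness of the equilibrium state
for the plane rotator ferromagnetic model}, Comm. Math. Phys. 58
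(1978).

\bibitem{ns} A. Naddaf, T. Spencer, \emph{On homogenization and scaling
limit of some gradient perturbations of a massless free field}, Comm.
Math. Phys. 183 (1997).

\bibitem{nf} D. R. Nelson, D. S. Fisher, \emph{Dynamics of classical XY
spins in one and two dimensions}, Phys. Rev. B 16 (1977).

\bibitem{nk} D. R. Nelson, J. M. Kosterlitz, \emph{Universal jump in
the superfluid density of two-dimensional superfluids}, Phys. Rev.
Lett. 39 (1977).

\bibitem{ovy} S. Olla, S. R. S. Varadhan, H.-T. Yau,
\emph{Hydrodynamical limit for a Hamiltonian system with weak noise},
Comm. Math. Phys. 155 (1993).

\bibitem{ox} S. Olla, L. Xu, \emph{Equilibrium fluctuation for an
anharmonic chain with boundary conditions in the Euler scaling limit},
Nonlinearity 33 (2020).

\bibitem{oai} OpenAI, \emph{BKT universality for height and planar spin
fields}, preprint (2026), \texttt{github.com/openai/math}.

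\bibitem{ri} V. Rivasseau, \emph{Lieb's correlation inequality for
plane rotors}, Comm. Math. Phys. 77 (1980).

\bibitem{sp} H. Spohn, \emph{Fluctuating hydrodynamics for a chain of
nonlinearly coupled rotators}, arXiv:1411.3907.

\bibitem{wo} U. Wolff, \emph{Collective Monte Carlo updating for spin
systems}, Phys. Rev. Lett. 62 (1989).

\end{thebibliography}

\end{document}
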